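\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\newcommand{\Exec}{\textsc{Exec}}
\newcommand{\nil}{\mathsf{nil}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\Hub}{\mathsf{Hub}}
\newcommand{\Pop}{\mathsf{Pop}}
\newcommand{\Fix}{\mathsf{Fix}}
\newcommand{\Adv}{\mathsf{Adv}}
\newcommand{\dom}{\mathsf{dom}}
\newcommand{\Setup}{\mathtt{setup}}
\newcommand{\Fill}{\mathtt{fill}}
\newcommand{\Query}{\mathtt{query}}
\newcommand{\Ent}{\mathbf{H}}
\newcommand{\Inf}{\mathbf{I}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Tg}{\mathcal{T}}
\newcommand{\Ls}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}

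\title{The Price of Bounded Sharing in Pointer Machines,\\ Almost Exactly}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent Does a pointer machine gain speed by letting many pointers share a node? If so, how much? The first question compares Sch\"onhage's storage modification machines with the bounded-degree machines of Kolmogorov and Uspensky, and goes back at least to 1980. We give an on-line problem over a finite alphabet that is solved in real time with unrestricted sharing, but takes time $\Omega(n\log n/\log\log n)$ with bounded in-degree. This is optimal up to the factor $\log\log n$. For in-degree $D$ between $2^{(\log\log n)^2}$ and $n$ we find the exact order, $\Theta(n\log n/\log D)$. Hence linear time requires polynomial in-degree, and polynomial in-degree is enough. The first bound also holds for write-once machines. The proof is a compression argument.
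\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
Pointer machines are the standard model of computation on linked data. Their memory is a graph, which a finite program inspects and rewires locally. The model has two classical forms. In the machines of Kolmogorov and Uspensky \cite{KU58} (shortened to KUMs) the graph has bounded degree. In Sch\"onhage's storage modification machines \cite{Sch80} (SMMs) only the out-degree is bounded, so that a node may be \emph{shared} by any number of pointers.

\paragraph{Sharing and Time.} A write to a shared node is seen at once through all the pointers to it. A KUM can imitate this by placing a tree between the pointers and the node, at the cost of a logarithmic factor. Sch\"onhage observed that SMMs simulate KUMs in real time and left the converse open. The question was taken up by Gurevich \cite{Gur88}, Shvachko \cite{Shv91}, and Petersen \cite{Pet12}. To our knowledge, the literature contains no super-constant lower bound on the overhead of this simulation.

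\paragraph{Contribution.} We determine the overhead up to a factor $\log\log n$ for every bound on the in-degree, and up to a constant when that bound is not too small. The hard problem, called \Exec, is to execute a stream of pointer instructions and to report the outcome of each test before reading on. An SMM does so in real time. For inputs of length $n$ and $2\le D\le n$, Theorem~\ref{thm:main} says that:
\begin{itemize}
\item with in-degree at most $D$, \Exec{} takes time $\Omega\big(n\log n/(\log D\cdot\log\log n)\big)$;
\item if moreover $\log D\ge(\log\log n)^2$, it takes time $\Omega(n\log n/\log D)$, which is optimal;
\item with unrestricted sharing but \emph{write-once} fields, it takes time $\Omega(n\log n/\log\log n)$.
\end{itemize}
The bounds concern total time, so they allow for amortization. They assume nothing about how a machine represents the bits that it receives.

\paragraph{Key Ingredients.} Our proof has a point in common with the \emph{Space KAM} of Accattoli, Dal Lago, and Vanoni \cite{ADLV24}, an abstract machine that gives the $\lambda$-calculus a reasonable measure of space. A linked structure with $s$ nodes takes about $s\log s$ bits. They avoid the logarithm by laying structures out \emph{flat}, with no data pointers, and by checking that only a few of the remaining pointers, those into the read-only input, need to be long. A similar saving appears in our lower bound. There are three ingredients.
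\begin{enumerate}
\item \emph{Flat traces}: the part of the heap explored by a query is laid out flat, and only a few of its nodes get a full address. Under bounded sharing, a small read-only map then identifies every node that matters. Thus a step is described by $O(\log D)$ bits, rather than by the $\Theta(\log n)$ bits of a pointer.
\item \emph{Many time scales}: a query reads arrays that are rewritten at very different rates, so a fast query does little work at most of these scales.
\item \emph{Short lists}: at such a scale, the flat trace narrows down the array position that was read to a short list, however the array is encoded.
\end{enumerate}
If the positions come from a random table, fast queries compress the table, which is impossible.

\paragraph{An Earlier Candidate.} It is not enough that the obvious algorithm for a problem uses large in-degree. Shvachko \cite{Shv91} proposed such a language, and showed that certain tree-like machines cannot recognize it in real time. Petersen \cite{Pet12} later recognized it in real time with a KUM. In our hard inputs, the shared nodes are rewritten long before the machine has had time to visit the pointers to them.

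\paragraph{Related Work: Pointer Machines.} Grigoriev \cite{Gri76} separated KUMs from Turing machines in real time. Ben-Amram and Galil \cite{BG92} proved a logarithmic gap between addresses and pointers for incompressible data. Pippenger \cite{Pip97} proved one between impure and pure Lisp for on-line programs that handle opaque symbols. His proof, like ours, describes a run with few bits per step and sets this against a random object. An opaque symbol has to be fetched from a place where it was stored. A bit does not, and most of our work goes into this difference.

\paragraph{Related Work: Data Structures.} We borrow several tools from cell-probe lower bounds. Time scales are the \emph{chronogram} of Fredman and Saks \cite{FS89}. Sampling memory cells is due to Panigrahy, Talwar, and Wieder \cite{PTW10}, and Larsen \cite{Lar12} combined it with chronograms. Our treatment of heavy and light cells follows Katz and Trevisan \cite{KT00}. Larsen, Weinstein, and Yu \cite{LWY18} explain why sampling is problematic for one-bit answers. We get around this by conditioning on the transcripts of other queries, after Ko and Weinstein \cite{KW20}, and on the event that a guessed transcript is valid, after Ko \cite{Ko26}. Lastly, we use the density-restoring partition of G\"o\"os, Pitassi, and Watson \cite{GPW17}. No cell-probe bound can give our theorem, since \Exec{} needs only $O(1)$ probes per symbol. We prove all that we need, apart from textbook facts about entropy.

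%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An Overview of the Obstacles and of the Ways Around Them}
Think of constant in-degree. The hard inputs first build some arrays of bits and a much larger table. Each row of the table holds $h$ pointers to random array cells. Then the arrays are rewritten over and over. In between, \emph{queries} select a row and ask for the $h$ bits that it points to. A query has length $\Theta(\log n)$, and a row has entropy $\Theta(h\log n)$. We want to show that a query takes $\Omega(h\log n)$ steps.

Suppose first that the machine keeps each bit in a node of its own. These nodes are few, and by bounded sharing so are the nodes close to them. A map of that region is negligible next to the table. Given the map, the flat trace of a query tells which bits were fetched, and hence gives the row. The trace must then have $\Omega(h\log n)$ bits, and we are done. For an arbitrary machine there are three obstacles.
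\begin{enumerate}
\item \emph{Bits may be encoded.} An answer may be computed from several nodes, none of which belongs to that bit. If different rows use different nodes for the same bit, however, a small random sample of the nodes serves some row for almost every bit. It then says too much about the array.
\item \emph{Queries visit too many nodes.} A small sample rarely contains all the nodes that a query needs. We therefore use many arrays, of geometrically growing size and lifetime. We cut the trace into small pieces and charge each piece to one array only.
\item \emph{Absent changes carry information.} The machine may record a bit by leaving a node untouched. From a sample one cannot tell an untouched node from one that changed and was not sampled. We show that only a limited set of \emph{suspect} nodes matters, and that finding some suspects untouched determines only logarithmically many further bits. The suspects are added to the map.
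\end{enumerate}
The second obstacle is handled in Sections~\ref{sect:inputs} and~\ref{sect:flat}, the other two in Section~\ref{sect:lists}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Pointer Preliminaries}\label{sect:prelim}

\paragraph{Machines.} A \emph{pointer machine} has a finite deterministic program, $d$ registers, and a heap of nodes with $d$ fields each. A register or field holds a node or $\nil$. The \emph{heap instructions} are
\[
r:=\nil\qquad r:=r'\qquad r:=\mathsf{new}\qquad r:=r'.f\qquad r.f:=r'.
\]
The fields of a new node are $\nil$. A load through $\nil$ gives $\nil$, and a store through $\nil$ does nothing. The program can also branch on $r=r'$, read an input symbol and branch on it, and write an output symbol. Every instruction is one step. Nodes need no labels, since a bit can be kept in a field that is either $\nil$ or the node itself. Up to constant delays, these machines are the SMMs.

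A machine is \emph{on-line} if it writes its $i$-th output after its $i$-th read and before the next one. Its time on an input of length $n$ is the number of steps up to the $n$-th output. It works in \emph{real time} if there are $O(1)$ steps between consecutive outputs. The initial configuration may depend on $n$, as long as it has at most $n$ nodes. This only strengthens our lower bounds.

\begin{defi}[Restricted machines]
A machine has \emph{in-degree at most $D=D(n)$} if, on inputs of length $n$, no node is ever held by more than $D$ fields. It is \emph{write-once} if it only stores into fields that hold $\nil$.
\end{defi}

\begin{defi}[The problem \Exec]
Fix five registers, initially $\nil$, and two fields $0,1$. The input symbols are the heap instructions over them, together with the tests $(r=r')?$. The input is executed from left to right on an initially empty heap. The $i$-th output is $1$ if the $i$-th symbol is a test that succeeds, and $0$ otherwise.
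\end{defi}

\paragraph{Upper Bounds.} An unrestricted machine solves \Exec{} in real time, by performing each instruction as it arrives. The next bounds are folklore, and are proved in Appendix~\ref{app:upper}.

\begin{prop}[Upper bounds]\label{prop:upper}
For $3\le D\le n$, \Exec{} is solved on-line with in-degree at most $D$ in time $O(n\log n/\log D)$. It is solved on-line by a write-once machine in time $O(n\log n)$.
\end{prop}

\paragraph{Configurations and Balls.} We number nodes $1,2,\ldots$ in order of creation, and call these numbers \emph{addresses}. The \emph{record} of an address is the tuple of its fields, all $\nil$ if the node does not exist yet. The extra address $0$ has as record the registers and the program counter. A \emph{configuration} is thus a map from addresses to records. We also see it as a directed graph, in which no edge enters $0$.

For a set $S$ of addresses, $\Out_r(S)$ is the set of addresses reachable from $S$ along at most $r$ edges. Dually, $\In_r(S)$ is the set of addresses from which $S$ is reachable along at most $r$ edges.

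\paragraph{Entropy.} Logarithms are binary, $[k]:=\{1,\ldots,k\}$, and $\Ent$ and $\Inf$ denote entropy and mutual information. The next lemma is the form in which we use \cite{GPW17}. Its proof is in Appendix~\ref{app:dense}.

\begin{lem}[Density restoring]\label{l:dense}
Let $x$ be a random element of $\{0,1\}^\mu$. Its support can be partitioned into parts $X_\kappa$, each with a set $F_\kappa\subseteq[\mu]$, so that:
\begin{enumerate}
\item $\Pr[x|_I=a\mid x\in X_\kappa]\le2^{-|I|/2}$ for all $I\subseteq[\mu]\setminus F_\kappa$ and $a\in\{0,1\}^I$;
\item $\Ex|F_\kappa|\le2(\mu-\Ent(x)+2)$, where $\kappa$ is the index of the part containing $x$.
\end{enumerate}
\end{lem}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Hard Inputs}\label{sect:inputs}
From here to Section~\ref{sect:main}, $M$ is an on-line machine for \Exec{} that either has in-degree at most $D$ or is write-once. In the first case let $\delta:=d+\lceil\log(D+2)\rceil$, and in the second let $\delta:=d$. In both cases,
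\begin{equation}\label{eq:out}
|\Out_r(S)|\le2^{\delta r}|S|.
\end{equation}
The length $n$ is taken sufficiently large. All $o(\cdot)$ estimates are for $n\to\infty$, uniformly in the levels and columns introduced below.

\paragraph{Parameters.} Let $m$ be the largest power of two with $m^{40}\le n$, and set
\[
\beta:=2^{\lceil7\log\log m\rceil},\qquad
L:=\Big\lfloor\frac{\log m}{\log\beta}\Big\rfloor,\qquad
m_\ell:=m\beta^\ell,\qquad K:=m^{30}.
\]
Then $m\le m_\ell\le m^2$ for $0\le\ell\le L$. We use a short and a long radius,
\[
\rho:=\Big\lceil\frac{\log\log m}{\delta}\Big\rceil,\qquad
\sigma:=\Big\lceil\frac{\log m}{\delta}\Big\rceil,\qquad\text{so that}\qquad
2^{\delta(\rho-1)}\le\log m,\quad 2^{\delta(\sigma-1)}\le m.
\]
Let $k:=\lceil\log\log m\rceil$ if $\delta\ge(\log\log m)^2$, and $k:=1$ otherwise. Let $h:=kL$. In both cases,
\begin{equation}\label{eq:k}
h\le\log m\qquad\text{and}\qquad k\log\log m\le2\delta\rho.
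\end{equation}

\paragraph{Arrays and Table.} For each \emph{level} $\ell\in[L]$ there is an array of $m_\ell$ bits. The \emph{table} $C$ has $K$ rows and $h$ columns, $k$ for each level. We write $\ell(e)$ for the level of column $e$. The entry $c_{j,e}\in[m_{\ell(e)}]$ is a position in the array of that level. Appendix~\ref{app:inputs} spells out the following three instruction sequences, whose lengths do not depend on $C$, $x$, or $j$.
\begin{itemize}
\item $\Setup(C)$, of length $m^{33}$, builds the arrays and the table.
\item $\Fill(\ell,x)$, of length $\Theta(m_\ell)$, writes $x\in\{0,1\}^{m_\ell}$ into array $\ell$.
\item $\Query(j)$, of length $\Theta(\log m)$, contains $h$ tests. The $e$-th one returns bit $c_{j,e}$ of array $\ell(e)$.
\end{itemize}

\paragraph{The Distribution.} A \emph{$0$-block} is a sequence of $m$ queries. For $\ell\ge1$, an \emph{$\ell$-block} is a $\Fill(\ell,\cdot)$ followed by $\beta$ many $(\ell-1)$-blocks. It contains $m_\ell$ queries and has length $\Theta(m_\ell\log m)$. The input consists of $\Setup(C)$, then as many $L$-blocks as fit, then padding up to length $n$. All table entries, all strings $x$, and all queried rows are uniform and independent. The number of queries is $\Theta(n/\log m)$, with absolute constants.

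Choose one of these queries uniformly at random, and define:
\begin{itemize}
\item $J$, its row, and $\omega$, its position together with the whole input before it;
\item $\Gamma$, the configuration of $M$ just after the last output that precedes the query;
\item $\Gamma_\ell$, the configuration just after the last output that precedes the enclosing $\ell$-block;
\item $x_\ell$, the string written at the start of that block;
\item $W_\ell$, the set made of $0$ and of the nodes with a field that changes between $\Gamma_\ell$ and $\Gamma$.
\end{itemize}
The last three items are functions of $\omega$. We have $W_1\subseteq\dots\subseteq W_L$, and $\Gamma$ agrees with $\Gamma_\ell$ outside $W_\ell$. The row $J$ is uniform and independent of $\omega$. The string $x_\ell$ is uniform and independent of $(C,\Gamma_\ell)$. For \emph{every} row $j$, running $\Query(j)$ from $\Gamma$ returns the bits $x_{\ell(e)}(c_{j,e})$.

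\paragraph{The Hypothesis to Refute.} Let $\eps>0$ be a small absolute constant. Until Section~\ref{sect:main} we assume that
\begin{equation}\label{eq:hyp}
M\text{ takes at most }T:=\eps^2nh/\delta\text{ steps on every input of length }n.
\end{equation}
Then $n\le T\le n\log m$, and there are at most $2T$ nodes. So addresses and records take $O(\log m)$ bits, and a random set of addresses or records of expected size $s$ has entropy $O((s+1)\log m)$.

The restriction on $M$ enters the proof only through the next lemma.

\begin{lem}[Few nodes are close to a recent change]\label{l:balls}
For all $\ell\in[L]$ and $r\ge0$ we have $\Ex|\In_r(W_\ell)|\le2^{\delta r}m_\ell\log^3m$, whether the ball is taken in $\Gamma$ or in $\Gamma_\ell$.
\end{lem}
\begin{proof}
Fix the input. All $\ell$-blocks contain equally many queries, so the enclosing one is uniform among them. Their number $b$ is $\Theta(n/(m_\ell\log m))$, whence $T/b=O(m_\ell\log^2m)$.

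Suppose that the in-degree is at most $D$. Counting the address $0$, a node has at most $D+1$ predecessors, so $|\In_r(W_\ell)|\le2^{\delta r}|W_\ell|$. A step changes at most one node, so the average of $|W_\ell|$ is at most $1+T/b$.

Suppose that $M$ is write-once. Every edge between nodes then persists in the final heap, and every node changes during at most $d$ of the $\ell$-blocks. In the final heap, a node $v$ reaches at most $2^{\delta r}$ nodes along at most $r$ edges. So $v$ can belong to $\In_r(W_\ell)$ for at most $d\,2^{\delta r}$ choices of the enclosing block. Summing over $v$, the average of $|\In_r(W_\ell)|$ is at most $1+2Td\,2^{\delta r}/b$.
\end{proof}

From now on, balls are taken in $\Gamma$ unless stated otherwise.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Flat Traces}\label{sect:flat}

\paragraph{Explorations.} One can run $\Query(j)$ with read-only access to $\Gamma$. First look up the record of $0$. Then look up the record of a node of $\Gamma$ the first time that it is held by a register. Keep all stores and all new nodes in private memory. Let $E_j$ be the set of addresses looked up. Its size is at most the number of steps plus $d+1$.

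Every $u\in E_j\setminus\{0\}$ occurs in a record that was looked up earlier. Its first such occurrence gives $u$ a parent, and a field or register of that parent. Thus $E_j$ is a tree with root $0$, whose edges are edges of $\Gamma$.

Let $\tau:=\eps h\log m/\delta$. By \eqref{eq:k} and $T\ge n$, we have $\log m\le\tau\le\log^2m$. Call the row $j$ \emph{short} if $|E_j|\le\tau$. By \eqref{eq:hyp}, the chosen query takes $O(T\log m/n)=O(\eps\tau)$ steps on average. For small $\eps$, Markov's inequality gives
\begin{equation}\label{eq:short}
\Pr[J\text{ is short}]\ge1/2.
\end{equation}

\begin{defi}[Anchors]
Let $r\ge1$. Split $E_j$ into $r$ classes according to depth modulo $r$, and take the first class of minimum size. Its members and the root are the \emph{$r$-anchors} of $j$.
\end{defi}
There are at most $|E_j|/r+1$ of them, and every node of $E_j$ lies at most $r-1$ tree edges below one.

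\paragraph{Dropping the Pointers.} Listing the addresses of $E_j$ costs $\Theta(\log m)$ bits per node. We lay the tree out flat and keep only a few long pointers, which resembles the layout in \cite{ADLV24}.

\begin{lem}[Flat trace]\label{l:flat}
Let $\Tg$ be a set of addresses and $j$ a short row. There is a string of $O(\eps h\log m+\log m)$ bits that, together with the restriction of $\Gamma$ to $\In_{\sigma-1}(\Tg)$, determines $E_j\cap\Tg$. The implied constant is absolute.
\end{lem}
\begin{proof}
Go through $E_j$ in pre-order. For each node write $d$ bits saying which fields lead to children, one bit saying whether it is in $\Tg$, and one bit saying whether it is a $\sigma$-anchor. For the $\sigma$-anchors, also write the address. The length is at most
\[
(d+2)\tau+(\tau/\sigma+1)\cdot O(\log m)=O(\delta\tau+\log m).
\]
A node $u\in E_j\cap\Tg$ lies at most $\sigma-1$ edges below an anchor, so the tree path from that anchor to $u$ stays in $\In_{\sigma-1}(\Tg)$. We know the address where the path starts, the fields that it follows, and the records along it. This gives the address of $u$.
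\end{proof}

\paragraph{Charging Anchors to Levels.} In the rest of the paper, \emph{anchor} means $\rho$-anchor. Let $N_0:=\emptyset$ and $N_\ell:=\In_{\rho-1}(W_\ell)$. These sets increase with $\ell$, and Lemma~\ref{l:balls} gives
\begin{equation}\label{eq:N}
\Ex|N_\ell|\le m_\ell\log^4m,\qquad\Ex|\In_{\sigma-1}(N_\ell)|\le m^4.
\end{equation}
Let $q:=\log m/(8\log\beta)$, so that $\beta^q=m^{1/8}$. A row is \emph{sparse at level $\ell$} if it is short and has at most $q$ anchors in $N_\ell\setminus N_{\ell-1}$.

\begin{lem}[Most levels are sparse]\label{l:sparse}
For small $\eps$, every short row is sparse at $L/2$ levels or more.
\end{lem}
\begin{proof}
By \eqref{eq:k}, the row has at most $\tau/\rho+1\le2\eps L\log m/\log\log m+1$ anchors. The sets $N_\ell\setminus N_{\ell-1}$ are disjoint, and $q\ge\log m/(64\log\log m)$. So at most $128\eps L+o(1)$ of these sets contain more than $q$ anchors.
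\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Traces Reveal the Table}\label{sect:lists}
We now show that, at a sparse level, the explored addresses almost give away the table entry. The decoder is allowed some \emph{advice}, which is common to all rows and much smaller than the table.

\begin{prop}[Short lists]\label{prop:lists}
For every column $e$ there is a random variable $\Adv_e$, a function of $\omega$ and of fresh randomness, that determines a set $\Tg_e$ of addresses and has the following properties.
\begin{enumerate}
\item \emph{Size}: $\Ent(\Adv_e)\le m^{25}$ and $\Ex|\In_{\sigma-1}(\Tg_e)|\le m^{23}$.
\item \emph{List}: if $J$ is short, then $\Adv_e$ and $E_J\cap\Tg_e$ determine a set $\Ls_e$ of at most $m^{2/3}$ positions.
\item \emph{Success}: $\Pr[J\text{ is sparse at level }\ell(e)\text{ and }c_{J,e}\notin\Ls_e]=o(1)$.
\end{enumerate}
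\end{prop}

The proof occupies this section. Fix $e$, let $\ell:=\ell(e)$, and abbreviate
\[
\mu:=m_\ell,\qquad x:=x_\ell,\qquad W:=W_\ell,\qquad c_j:=c_{j,e}.
\]
\emph{Sparse} means sparse at level $\ell$.

\paragraph{Popular and Heavy Anchors.} The following notions depend on $\omega$ only.
\begin{itemize}
\item An address is \emph{popular} if it is an anchor of at least $Km^{1/4}/\mu$ short rows. The popular addresses form the set $\Pop$.
\item A pair $(a,i)$ is \emph{heavy} if $a$ is an anchor of at least $Km^{-1/4}/\mu$ short rows $j$ with $c_j=i$.
\item For a sparse row $j$, let $A_j$ be the set of its anchors in $N_\ell\setminus(N_{\ell-1}\cup\Pop)$. Thus $|A_j|\le q$.
\item A row $j$ is \emph{spread} if it is sparse and no pair $(a,c_j)$ with $a\in A_j$ is heavy.
\end{itemize}
A short row has at most $\tau$ anchors. Hence $|\Pop|\le\tau\mu m^{-1/4}\le\mu/\beta$, and there are at most $\tau\mu m^{1/4}\le m^3$ heavy pairs. An address that is not popular is in fewer than $m^{1/2}$ heavy pairs. For a short row $j$, the set
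\begin{equation}\label{eq:heavy}
\{\,i\mid(a,i)\text{ is heavy for some }a\in(E_j\cap N_\ell)\setminus\Pop\,\}
\end{equation}
therefore has at most $\tau m^{1/2}$ elements. It contains $c_j$ whenever $j$ is sparse but not spread. It remains to deal with spread rows.

\paragraph{Patches and Replays.} Let the \emph{sample} $R$ contain each address with probability $1/\beta$, independently of everything else. The \emph{patch} $P$ is the restriction of $\Gamma$ to
\[
\Out_{\rho-1}\big(N_{\ell-1}\cup\Pop\cup(N_\ell\cap R)\big).
\]
By \eqref{eq:out} and \eqref{eq:N}, its expected size is at most $3\mu\log^5m/\beta\le3\mu/\log^2m$. Hence
\begin{equation}\label{eq:patch}
\Ent(P)=o(\mu).
\end{equation}

Let $\Hub$ be the set of addresses $u$ for which $\In_{\sigma-1}(\{u\})$, taken in $\Gamma_\ell$, has more than $m^{14}$ elements. (It can be non-empty only in the write-once case.) By Lemma~\ref{l:balls} and Markov's inequality,
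\begin{equation}\label{eq:hub}
\Pr[\Hub\cap W\ne\emptyset]\le m^{-10}.
\end{equation}

To \emph{replay} row $j$ is to run the exploration of $\Query(j)$, answering a look-up of $u$ from $P$ if $u\in\dom(P)$ and from $\Gamma_\ell$ otherwise. If the replay does not complete the query within $\tau$ look-ups, let $Z_j:=\bot$. Otherwise let $Z_j:=(c_j,y_j,B_j)$. Here $y_j$ is the answer obtained for column $e$, and $B_j$ is the set of addresses looked up outside $\dom(P)\cup\Hub$. One may read $Z_j$ as the claim that \emph{if nothing in $B_j$ has changed, then $x(c_j)=y_j$}. Note that $Z_j$ is a function of $C$, $\Gamma_\ell$, $P$, and $j$.

\begin{lem}[Replays]\label{l:replay}\leavevmode
\begin{enumerate}
\item \emph{Soundness}: if $Z_j\ne\bot$ and $W$ is disjoint from $B_j\cup\Hub$, then $x(c_j)=y_j$.
\item \emph{Completeness}: if $j$ is sparse and $A_j\subseteq R$, then $Z_j\ne\bot$, $B_j=E_j\setminus(\dom(P)\cup\Hub)$, and $B_j\cap W=\emptyset$.
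\end{enumerate}
\end{lem}
\begin{proof}
A look-up is answered as in $\Gamma$ unless its address is in $W\setminus\dom(P)$. In point 1 the replay makes no such look-up, so it is the true run.

For point 2, let $u\in E_j\cap W$. It lies at most $\rho-1$ edges below an anchor $a$, and so $a\in N_\ell$. Then $a$ is in $N_{\ell-1}$, in $\Pop$, or in $A_j\subseteq N_\ell\cap R$. In each case $u\in\dom(P)$. All look-ups of the true run are thus answered correctly, and the replay coincides with it.
\end{proof}

\paragraph{Views.} The claim $Z_J$ and the pair $(x,W)$ are correlated, through the patch and through $\Gamma_\ell$. We cannot hand $\Gamma_\ell$ to the decoder, since it contains the table. We show it the claims of many other rows instead, until one more claim says almost nothing new about $(x,W)$. Let $J_1,J_2,\ldots$ be uniform rows, independent of everything else.

\begin{lem}[Views]\label{l:view}
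There is a random variable $V$, a function of $\omega$, $R$, and $J_1,J_2,\ldots$, that determines a set $\Fix\subseteq[\mu]$ and satisfies:
\begin{enumerate}
\item $\Ent(V)\le m^{24}$ and $\Ex|\Fix|=o(\mu)$;
\item $\Pr[x|_I=a\mid V]\le2^{-|I|/2}$ for all $I\subseteq[\mu]\setminus\Fix$ and $a\in\{0,1\}^I$;
\item $\Inf(Z_J;(x,W)\mid V)\le m^{-20}$.
\end{enumerate}
\end{lem}
\begin{proof}
By Lemma~\ref{l:balls} with $r=0$, we have $\Ent(x,W)\le m^3$. The chain rule gives
\[
\sum_{0\le s<m^{23}}\Inf\big(Z_{J_{s+1}};(x,W)\mid P,Z_{J_1},\ldots,Z_{J_s}\big)\le m^3.
\]
Fix an $s$ whose term is at most $m^{-20}$, and let $V_0:=(P,Z_{J_1},\ldots,Z_{J_s})$. Replacing $J_{s+1}$ by $J$ does not change the joint law, so $\Inf(Z_J;(x,W)\mid V_0)\le m^{-20}$.

The variable $V_0$ is a function of $P$ and of $(C,\Gamma_\ell,J_1,\ldots,J_s)$, and the latter is independent of $x$. So $\Ent(x\mid V_0)\ge\mu-\Ent(P)$. For each value of $V_0$, apply Lemma~\ref{l:dense} to the conditional law of $x$. Let $\kappa$ be the index of the part containing $x$, and put $V:=(V_0,\kappa)$ and $\Fix:=F_\kappa$.

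Point 2 holds by construction. By \eqref{eq:patch}, $\Ex|\Fix|\le2(\Ent(P)+2)=o(\mu)$. Moreover, $\Ent(V)\le\Ent(P)+s\cdot O(\log^3m)+\mu\le m^{24}$. Finally, $\kappa$ is a function of $(V_0,x)$, so
\[
\Inf(Z_J;(x,W)\mid V_0)=\Inf(Z_J;\kappa\mid V_0)+\Inf(Z_J;(x,W)\mid V),
\]
which gives point 3.
\end{proof}

\paragraph{Suspects.} For a value $v$ of $V$, write $\Pr_v$ for the law of $(x,W)$ given $V=v$. The \emph{suspects} are the addresses in
\[
U(v):=\{\,u\mid{\Pr}_v[u\in W]\ge m^{-5}\,\},\qquad\text{so that}\qquad\Ex|U(V)|\le m^5\,\Ex|W|\le m^8.
\]
Given a set $B$ of addresses, we list the bits that are settled by knowing that $B$ is unchanged. If $\Pr_v[B\cap W=\emptyset]<1/m$, let $\Ls(v,B):=\emptyset$. Otherwise let
\[
\Ls(v,B):=\big\{\,i\in[\mu]\setminus\Fix\ \big|\ {\Pr}_v[B\cap W=\emptyset\text{ and }x(i)\ne y]\le m^{-4}\text{ for some }y\in\{0,1\}\,\big\}.
\]

\begin{lem}[Absent changes settle few bits]\label{l:absent}
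We always have $|\Ls(v,B)|\le2\log(2m)$. Moreover,
\[
\Pr\big[\,Z_J\ne\bot,\ \ B_J\cap W=\emptyset,\ \ c_J\notin\Fix\cup\Ls(V,B_J\cap U(V))\,\big]\le2/m.
\]
\end{lem}
\begin{proof}
Suppose that $\Ls(v,B)$ has $t\ge1$ elements. As $t\le m^2$, the corresponding bits all take their respective values $y$ with $\Pr_v$-probability at least $1/m-m^{-2}\ge1/(2m)$. By Lemma~\ref{l:view}.2, this probability is at most $2^{-t/2}$. Hence $t\le2\log(2m)$.

For a value $v$ and a fixed triple $z=(c,y,B)$, define
\[
\alpha(v,z):={\Pr}_v[B\cap W=\emptyset],\qquad
\gamma(v,z):={\Pr}_v[B\cap W=\emptyset\text{ and }x(c)\ne y],
\]
and let $\gamma(v,\bot):=0$. Draw $(x',W')$ from $\Pr_V$, independently of $Z_J$ given $V$. By Lemma~\ref{l:view}.3 and Pinsker's inequality, the laws of $(V,Z_J,x,W)$ and $(V,Z_J,x',W')$ are within total variation distance $m^{-10}$. We use this twice.
\begin{itemize}
\item By soundness and \eqref{eq:hub}, the event ``$Z_J\ne\bot$, $B_J\cap W=\emptyset$, and $x(c_J)\ne y_J$'' has probability at most $m^{-10}$. Its primed version has probability $\Ex\,\gamma(V,Z_J)$, which is thus at most $2m^{-10}$. So $\gamma(V,Z_J)>m^{-5}$ with probability at most $2m^{-5}$.
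\item The event ``$Z_J\ne\bot$, $B_J\cap W'=\emptyset$, and $\alpha(V,Z_J)<1/m$'' has probability at most $1/m$, by the definition of $\alpha$. So its unprimed version has probability at most $1/m+m^{-10}$.
\end{itemize}
Therefore, outside an event of probability at most $2/m$, the conditions $Z_J\ne\bot$ and $B_J\cap W=\emptyset$ imply $\alpha\ge1/m$ and $\gamma\le m^{-5}$.

Take $v$ and $z=(c,y,B)$ with these two bounds, and let $B':=B\cap U(v)$. Then $\Pr_v[B'\cap W=\emptyset]\ge\alpha\ge1/m$. The at most $\tau$ addresses of $B\setminus B'$ are not suspects, so
\[
{\Pr}_v[B'\cap W=\emptyset\text{ and }x(c)\ne y]\le\gamma+\tau m^{-5}\le m^{-4}.
\]
Hence $c\in\Fix\cup\Ls(v,B')$.
\end{proof}

\paragraph{Lucky Samples.} Completeness applies only when $A_J\subseteq R$. This event is rare, and we must check that conditioning on it does not push $c_J$ into $\Fix$. For an event $\mathcal E$, let
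\[
Q(\mathcal E):=\Ex\big[\one\{J\text{ is spread}\}\cdot\beta^{|A_J|}\cdot\one\{A_J\subseteq R\}\cdot\one_{\mathcal E}\big].
\]
This is the probability that $J$ is spread and $\mathcal E$ holds when, given $\omega$ and $J$, the sample is drawn conditioned on containing $A_J$. Since $\beta^{|A_J|}\le\beta^q$,
\begin{equation}\label{eq:Q}
Q(\mathcal E)\le m^{1/8}\Pr[\mathcal E].
\end{equation}

\begin{lem}[Luck does not fix the entry]\label{l:luck}
$Q(c_J\in\Fix)=o(1)$.
\end{lem}
\begin{proof}
Let $S_i$ be the set of spread rows $j$ with $c_j=i$, and let
\[
\nu_i:=\frac{|S_i|}{K},\qquad
g_i:=\frac1K\sum_{j\in S_i}\beta^{|A_j|}\one\{A_j\subseteq R\}.
\]
The row $J$ is independent of $(\omega,R,V)$. Averaging over it,
\begin{equation}\label{eq:split}
Q(c_J\in\Fix)=\Ex\sum_{i\in\Fix}g_i\ \le\ \Ex\sum_{i\in[\mu]}|g_i-\nu_i|+\Ex\sum_{i\in\Fix}\nu_i.
\end{equation}

For the first term, fix $\omega$. Each variable $\beta^{|A_j|}\one\{A_j\subseteq R\}$ has mean $1$. The covariance of those for $j$ and $j'$ is $\beta^{|A_j\cap A_{j'}|}-1$, which is $0$ if the sets are disjoint and at most $m^{1/8}$ otherwise. A row $j\in S_i$ is spread, so $A_j$ meets $A_{j'}$ for at most $qKm^{-1/4}/\mu$ rows $j'\in S_i$. Thus $g_i$ has mean $\nu_i$ and variance at most $\nu_i\,q\,m^{-1/8}/\mu$. Since $\sum_i\sqrt{\nu_i}\le\sqrt\mu$, the first term is at most $(q\,m^{-1/8})^{1/2}=o(1)$.

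For the second term, let $\varphi_i\ge\nu_i$ be the fraction of all rows with $c_j=i$. Over the random table, $\varphi_i$ has mean $1/\mu$ and variance at most $1/(\mu K)$. So the second term of \eqref{eq:split} is at most
\[
\frac{\Ex|\Fix|}{\mu}+\sum_{i\in[\mu]}\Ex\Big|\varphi_i-\frac1\mu\Big|\le o(1)+\sqrt{\mu/K}=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lists}]
A \emph{trial} is a choice of $R,J_1,J_2,\ldots$. Together with $\omega$, it determines a view $V$ and the set
\[
U^*:=U(V)\setminus(\dom(P)\cup\Hub).
\]
Make $\lceil m^{1/4}\rceil$ independent trials. Let $\Adv_e$ consist of $N_\ell$, $\Pop$, the heavy pairs, and the pair $(V,U^*)$ of each trial. Let $\Tg_e$ be the union of $N_\ell$ and of all the sets $U^*$.

\emph{Size.} The bound $\Ent(\Adv_e)\le m^{25}$ follows from the sizes computed above and from Lemma~\ref{l:view}.1. A path in $\Gamma$ either meets $W\subseteq N_\ell$ or is also a path in $\Gamma_\ell$. Since $U^*$ contains no hub, at most $m^{14}|U^*|$ addresses of $\In_{\sigma-1}(U^*)$ lie outside $\In_{\sigma-1}(N_\ell)$. With \eqref{eq:N},
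\[
\Ex|\In_{\sigma-1}(\Tg_e)|\le m^4+\lceil m^{1/4}\rceil\,m^{14}\,m^8\le m^{23}.
\]

\emph{List.} Let $\Ls_e$ be the union of the set \eqref{eq:heavy} for $j=J$ and of the sets $\Ls(V,E_J\cap U^*)$ over all trials. It is determined by $\Adv_e$ and $E_J\cap\Tg_e$. For short $J$ its size is at most $\tau m^{1/2}+2\lceil m^{1/4}\rceil\log(2m)\le m^{2/3}$.

\emph{Success.} If $J$ is sparse but not spread, then \eqref{eq:heavy} contains $c_J$. Suppose that $J$ is spread, and call a trial \emph{lucky} if $A_J\subseteq R$. Given $\omega$ and $J$, no trial is lucky with probability at most $(1-m^{-1/8})^{m^{1/4}}=o(1)$. Otherwise, the first lucky trial is distributed as a single trial conditioned on being lucky. So the probability that $J$ is spread and $c_J\notin\Ls_e$ is at most
\[
o(1)+Q(c_J\in\Fix)+Q\big(c_J\notin\Fix\cup\Ls(V,E_J\cap U^*)\big).
\]
The middle term is $o(1)$ by Lemma~\ref{l:luck}. In a lucky trial, completeness gives $Z_J\ne\bot$, $B_J\cap W=\emptyset$, and $B_J\cap U(V)=E_J\cap U^*$. By Lemma~\ref{l:absent} and \eqref{eq:Q}, the last term is then at most $2m^{-7/8}$.
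\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Bounded Sharing is Slow}\label{sect:main}
A single flat trace serves all the columns of a row. This is what makes it too short for the information that it carries.

\begin{thm}[The price of bounded sharing]\label{thm:main}
Let $M$ be a pointer machine that solves \Exec{} on-line, and let $t(n)$ be its worst-case time on inputs of length $n$.
\begin{enumerate}
\item \emph{Any in-degree}: if $M$ has in-degree at most $D=D(n)\ge2$, then
\[
t(n)=\Omega\Big(\frac{n\log n}{\log D\cdot\log\log n}\Big).
\]
\item \emph{Large in-degree}: if moreover $\log D\ge(\log\log n)^2$, then $t(n)=\Omega(n\log n/\log D)$.
\item \emph{Write-once}: if $M$ is write-once, of any in-degree, then $t(n)=\Omega(n\log n/\log\log n)$.
\end{enumerate}
\end{thm}
\begin{proof}
We show that \eqref{eq:hyp} fails for a small $\eps$ and all large $n$. Assume that it holds. Apply Proposition~\ref{prop:lists} to every column, and let $\Tg:=\bigcup_e\Tg_e$. Let $\Adv$ consist of all the $\Adv_e$ and of the restriction of $\Gamma$ to $\In_{\sigma-1}(\Tg)$. Then $\Ent(\Adv)\le m^{26}\le K$, and $J$ is independent of $(C,\Adv)$.

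Write $C_j$ for the $j$-th row of the table, and $\Lambda:=\sum_e\log m_{\ell(e)}$ for its entropy. The advice says little about a typical row:
\begin{equation}\label{eq:lower}
\Ent(C_J\mid\Adv,J)=\frac1K\sum_j\Ent(C_j\mid\Adv)\ge\frac{\Ent(C)-\Ent(\Adv)}{K}\ge\Lambda-1.
\end{equation}

Let $\Phi$ be the string of Lemma~\ref{l:flat} for $J$ and $\Tg$ if $J$ is short, and a fixed symbol otherwise. Then $\Ent(\Phi)=O(\eps h\log m+\log m)$. When $J$ is short, $\Adv$ and $\Phi$ determine $E_J\cap\Tg$, and thus all the lists $\Ls_e$.

Let $\pi_e$ be the probability that $J$ is short and $c_{J,e}\in\Ls_e$. By \eqref{eq:short}, Lemma~\ref{l:sparse}, and Proposition~\ref{prop:lists}.3, we have $\sum_e\pi_e\ge(1/4-o(1))h$. Spending one bit to say whether this event occurs, and using $m_{\ell(e)}\ge m$,
\[
\Ent(c_{J,e}\mid\Adv,\Phi)\le1+\tfrac23\pi_e\log m+(1-\pi_e)\log m_{\ell(e)}\le1+\log m_{\ell(e)}-\tfrac13\pi_e\log m.
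\]
Summing over the columns,
\[
\Ent(C_J\mid\Adv,J)\le\Ent(\Phi)+h+\Lambda-\big(\tfrac1{12}-o(1)\big)h\log m.
\]
Since $h\to\infty$, the right-hand side is at most $\Lambda-(\frac1{12}-O(\eps)-o(1))\,h\log m$. For small $\eps$ this contradicts \eqref{eq:lower}.

Hence $t(n)>\eps^2nh/\delta$. We always have $h\ge L=\Omega(\log n/\log\log n)$. Moreover, $\delta=O(\log D)$ in point 1 and $\delta=O(1)$ in point 3, which proves these points. In point 2 we have $\delta\ge(\log\log m)^2$, so $k=\lceil\log\log m\rceil$ and $h=\Omega(\log n)$.
\end{proof}

\begin{cor}[Linear time means polynomial sharing]
\Exec{} can be solved on-line in linear time with in-degree at most $n^{\eta}$, for every fixed $\eta>0$. Conversely, if it is solved on-line in linear time with in-degree at most $D$, then $D=n^{\Omega(1)}$.
\end{cor}
\begin{proof}
The first claim follows from Proposition~\ref{prop:upper}. For the second, apply Theorem~\ref{thm:main}.2 to $D':=\max\{D,2^{(\log\log n)^2}\}$. This gives $\log D'=\Omega(\log n)$, and so $D'=D$ for large $n$.
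\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Kolmogorov--Uspensky Machines and Other Models}

\paragraph{Sch\"onhage's Question.} A step of a KUM rewrites a neighborhood of fixed radius in a labeled graph of bounded degree. Represent each edge by two opposite pointers, and each label by a few fields. A step then becomes $O(1)$ steps of a pointer machine of constant in-degree. If a binary input alphabet is required, the symbols of \Exec{} can be coded by blocks of fixed length. So Theorem~\ref{thm:main}.1 applies.

\begin{cor}[KUMs are slower than SMMs]
There is a real-time SMM such that every on-line simulation of it by a KUM takes time $\Omega(n\log n/\log\log n)$. In particular, KUMs do not simulate SMMs in real time.
\end{cor}

\paragraph{Call-by-Need.} The write-once case brings us back to the $\lambda$-calculus. Fix a program with constructors and recursive definitions, and run it on Sestoft's lazy machine with trimmed environments \cite{Ses97}. The input is a lazy list whose unevaluated tail performs a read when it is forced.

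The code of every closure is one of finitely many sub-terms, and its flat environment has boundedly many entries. A closure is thus a node whose fields are filled once. One more field, filled at the update, points to its value. The stack is an immutable list. So every transition takes $O(1)$ steps of a write-once machine. By Theorem~\ref{thm:main}.3, a lazy program that solves \Exec{} on-line makes $\Omega(n\log n/\log\log n)$ transitions. By contrast, Bird, Jones, and de Moor \cite{BJdM97} solve Pippenger's problem lazily in linear time.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Conclusions}
The speed of SMMs rests on nodes that are both widely shared and repeatedly overwritten. Giving up either feature costs an almost logarithmic factor, as summarized in Figure~\ref{fig:summary}. That factor comes from the gap between linked and flat representations, which \cite{ADLV24} had to eliminate in order to measure space.

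For constant in-degree and for write-once machines, a factor $\log\log n$ remains between our bounds. It comes from the ratio $\beta$ between consecutive levels, and we do not know whether it can be removed. Our proof also relies on the machines being on-line, and says nothing about off-line simulations.

\begin{figure}[h]
\centering\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|c|c|}
\hline
\textbf{Machines} & \textbf{Lower bound} & \textbf{Upper bound}\\
\hline
Unrestricted (SMMs) & $n$ & $n$\\
Constant in-degree (KUMs) & $n\log n/\log\log n$ & $n\log n$\\
In-degree $D$, with $3\le D\le n$ & $n\log n/(\log D\cdot\log\log n)$ & $n\log n/\log D$\\
In-degree $D$, with $2^{(\log\log n)^2}\le D\le n$ & $n\log n/\log D$ & $n\log n/\log D$\\
Write-once & $n\log n/\log\log n$ & $n\log n$\\
\hline
\end{tabular}
\caption{The on-line time of \Exec, up to constant factors (Theorem~\ref{thm:main} and Proposition~\ref{prop:upper}).}
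\label{fig:summary}
\end{figure}

\appendix
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs of Section~\ref{sect:prelim}}

\subsection{Proof of Proposition~\ref{prop:upper}}\label{app:upper}
Let $g:=\lfloor\log(D-1)\rfloor$. The initial configuration holds a list of length $g$, which for constant $D$ can be built by the program. A simulated node is represented by a \emph{body} and a tree of \emph{proxies}, with all leaves at the same depth. Each proxy points to its parent, the root points to the body, and the body points to the newest leaf. Simulated registers hold bodies. Simulated fields are kept in bodies and point to leaves. A proxy is \emph{full} once it has received $2^g$ pointers from children or from simulated fields, counting those that were later overwritten.

A load climbs from a leaf to its body. A store uses the newest leaf of the stored node. If that leaf is full, the machine first climbs to the nearest ancestor that is not full, adding a new root if there is none, and hangs a new branch from it. The in-degree is at most $2^g+1\le D$. There are at most $n$ stores, so the trees have height $O(\log n/g)$.

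To detect fullness, each proxy has its own binary counter. Whenever the counter gains a digit, its length is compared with $g$, at a cost proportional to that of the carry. An increment thus takes amortized constant time, and the total time is $O(n\log n/\log D)$.

For the write-once bound, which is essentially in \cite{Pip97}, name the simulated nodes by binary strings and keep their records in a binary trie. Nothing is overwritten: a store copies the path from the root to the record. Loads, stores, allocations, and comparisons of names take $O(\log n)$ steps each.\qed

\subsection{Proof of Lemma~\ref{l:dense}}\label{app:dense}
We remove the parts one at a time. Let $Y_\kappa$ be what is left of the support before step $\kappa$, and let $w_\kappa:=\Pr[x\in Y_\kappa]$. Choose an inclusion-maximal set $F_\kappa$ for which some assignment $a$ satisfies
\[
\Pr[x|_{F_\kappa}=a\mid x\in Y_\kappa]\ge2^{-|F_\kappa|/2}.
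\]
The empty set qualifies, so such a set exists. Let $X_\kappa$ consist of the elements of $Y_\kappa$ that agree with $a$. If point 1 failed for some $I$, then $F_\kappa\cup I$ would qualify too, against maximality.

For point 2, note that $\Pr[x\in X_\kappa]\ge w_\kappa2^{-|F_\kappa|/2}$, and that $X_\kappa$ has at most $2^{\mu-|F_\kappa|}$ elements. Therefore
\[
\Ent(x)=\Ent(\kappa)+\Ent(x\mid\kappa)\le\Ex\log\frac1{w_\kappa}+\frac12\Ex|F_\kappa|+\mu-\Ex|F_\kappa|.
\]
It remains to observe that
\[
\Ex\log\frac1{w_\kappa}=\sum_\kappa(w_\kappa-w_{\kappa+1})\log\frac1{w_\kappa}\le\int_0^1\log\frac1w\,dw<2.\qed
\]

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The Instruction Sequences of Section~\ref{sect:inputs}}\label{app:inputs}
Call the five registers $\mathsf r,\mathsf a,\mathsf b,\mathsf c,\mathsf z$. The last one is never assigned, so it holds $\nil$. All lists are linked through field $0$, and padding is done with $\mathsf a:=\mathsf a$.

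\paragraph{Setup.} The sequence $\Setup(C)$ builds the following structure under a node held by $\mathsf r$.
\begin{itemize}
\item Field $0$ starts a list of $L$ nodes. Field $1$ of the $\ell$-th one starts array $\ell$, which is a list of $m_\ell$ cells. A cell holds the bit $1$ if its field $1$ is the cell itself, and $0$ if that field is $\nil$.
\item Field $1$ is the root of a complete binary tree of depth $\log K$, whose leaves are indexed by the rows. Field $0$ of leaf $j$ starts a list of $h$ nodes. Field $1$ of the $e$-th one points to cell $c_{j,e}$ of array $\ell(e)$.
\end{itemize}
There are $O(Kh)$ nodes. Each is reached from $\mathsf r$ along $O(m^2)$ edges, without using the pointers of the table. So the structure is built by $O(Khm^2)\le m^{33}$ instructions, which we pad to exactly $m^{33}$.

\paragraph{Fill.} The sequence $\Fill(\ell,x)$ starts with $\mathsf a:=\mathsf r$, then $\ell$ copies of $\mathsf a:=\mathsf a.0$, then $\mathsf a:=\mathsf a.1$. For each $i\in[m_\ell]$ it continues with $\mathsf a.1:=\mathsf a$ if $x(i)=1$ and with $\mathsf a.1:=\mathsf z$ otherwise, followed by $\mathsf a:=\mathsf a.0$. Its length is $\ell+2+2m_\ell$.

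\paragraph{Query.} The sequence $\Query(j)$ starts with $\mathsf a:=\mathsf r.1$, followed by $\mathsf a:=\mathsf a.f$ for each of the $\log K$ bits $f$ of the path to leaf $j$. It ends with $h$ copies of
\[
\mathsf a:=\mathsf a.0;\qquad\mathsf b:=\mathsf a.1;\qquad\mathsf c:=\mathsf b.1;\qquad(\mathsf b=\mathsf c)?
\]
Its length is $1+30\log m+4h=\Theta(\log m)$.

\end{document}
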